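\documentclass[a4paper,10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}%
  \noindent{\bf\thesubsection}\ {\sl #1.}\ }
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\zp}{\ZZ[\frac1p]}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ov}{\overline}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}

\title{Finiteness for smooth representations of $p$-adic groups\\
by descent along the Moy--Prasad filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

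\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive $p$-adic group and $R$ a commutative ring in
which $p$ is invertible. We give an elementary proof that second adjointness
holds for smooth $RG$-modules, and that the Hecke algebras of $G$ are noetherian
when $R$ is. Dat obtained this for linear and classical groups from explicit
type theory. Dat, Helm, Kurinczuk and Moss obtained it for all groups from the
work of Fargues and Scholze. We use neither. A minimisation argument shows that
every non-zero representation contains a type which comes, at each level of the
Moy--Prasad filtration, from a cuspidal type of a Levi subgroup. Such a type can
be carried across the walls of the building, and second adjointness follows.
Noetherianity is then deduced from Bernstein's description of the centre
over $\CC$.
\end{abstract}

\tableofcontents

\section{Introduction}

\para{The problem}
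Let $F$ be a non-archimedean local field of residue characteristic $p$, let $G$
be the group of $F$-points of a connected reductive group, and let $R$ be a
commutative $\zp$-algebra. Write $\Mod_R(G)$ for the category of smooth
$RG$-modules, and $\HH_R(G,H)$ for the Hecke algebra of an open pro-$p$ subgroup
$H$. For $R=\CC$, Bernstein proved that these algebras are noetherian \cite{BD}
and that parabolic induction has a Jacquet functor as right adjoint \cite{Ber}.
His arguments use the projectivity of cuspidal representations modulo the
centre, which fails for general $R$.

Dat \cite[Th.~1.3]{Dat} showed that second adjointness implies noetherianity,
using his theory of $\nu$-tempered representations \cite{Datnu}. He then proved
second adjointness for linear groups, for classical groups with $p\ne2$, and in
relative rank one \cite[Th.~1.5]{Dat}. The first two cases use the semisimple
characters of Bushnell--Kutzko and Stevens, and smooth models attached to them.
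Arbitrary groups were treated by Dat, Helm, Kurinczuk and Moss
\cite{DHKM1,DHKM2}. Their proof combines the excursion operators of Fargues and
Scholze \cite{FS} with a finiteness theorem for moduli spaces of Langlands
parameters, and it is the only proof for arbitrary groups that we know of. The
geometric second adjointness of \cite{HHS} depends on it, and the quantitative
results of \cite{GLMS} concern complex coefficients.

\para{Main theorems}
For a parabolic subgroup $P=MU$ with opposite $\ov P=M\ov U$, let $i_P$ and
$r_P:V\mapsto V_U$ be the unnormalised parabolic functors, and let $\delta_P$ be
the modulus character. We prove the following two statements, with no hypothesis
on $G$, $F$ or $p$.

\begin{theo}\label{thadj}
The functor $\delta_P^{-1}r_P:\Mod_R(G)\to\Mod_R(M)$ is right adjoint to
$i_{\ov P}$.
\end{theo}

\begin{theo}\label{thnoeth}
If $R$ is noetherian, then every subobject of a finitely generated object of
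$\Mod_R(G)$ is finitely generated. For every open pro-$p$ subgroup $H$, the
algebra $\HH_R(G,H)$ is noetherian, and it is a finite module over its centre.
\end{theo}

They contain both main theorems of \cite{Dat}. The statements are known by
\cite{DHKM1,DHKM2}; our contribution is the proof. Theorem \ref{thadj} needs only
the standard facts on buildings listed in \ref{nota} and the representation
theory of finite $p$-groups. Theorem \ref{thnoeth} needs in addition Bernstein's
centre over $\CC$, recalled in \ref{centre}.

\para{The method and its sources}
As in \cite[\S3]{Dat}, we follow a line in the building and compare the averages
over compact subgroups of $U$ on the two sides of each wall. The comparison is
made only for certain vectors, and the difficulty is to find enough of them.
Instead of constructing them, we define a class of \emph{good types} by an
abstract condition. A conjugacy statement (\ref{conj}) replaces the usual
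intertwining computations, and a minimisation argument (\ref{exist}) replaces
the exhaustion theorems. These two results, and the integrality argument of
section \ref{snoeth}, are the parts we believe to be new.

Several ideas are borrowed. Proposition \ref{iwa} is a complex form of
\cite[Prop.~2.2]{Dat} and its complements; we include its short proof. The
identity used to cross a wall is that of Howlett and Lehrer \cite{HL}, as adapted
in \cite[\S5]{Dat}. Lowering a level by moving a point of the building is the
method of Moy and Prasad \cite{MP1,MP2}, and doing so repeatedly recalls the
refinement of strata in \cite{BK,St}. Good types are modelled on closed orbits in
invariant theory, and \ref{conj} on Luna's criterion, whose rational form is the
Levi ascent of \cite{BHMR}. The passage from stabilisation to second adjointness
is Bernstein's. The central elements of section \ref{snoeth} imitate the
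functions of Frobenius used in \cite{DHKM1}.

\para{Organisation of the article}
Section \ref{siwa} treats representations of pro-$p$ groups with an Iwahori
decomposition. Section \ref{sgood} introduces good types and proves that they
exist. Section \ref{spar} crosses the walls and proves Theorem \ref{thadj}.
Section \ref{snoeth} proves Theorem \ref{thnoeth}, using a bound on the level of
subobjects which is given in the appendix.

\para{Notation}\label{nota}
Parabolic and Levi subgroups are groups of $F$-points. The notation $P=LN$ means
that $L$ is a Levi factor and $N$ the unipotent radical, and then
$\ov P=L\ov N$. We also write $N_P$ for $N$, and ${}^gH$, ${}^g\pi$ for
conjugates. For a closed pro-$p$ subgroup $H$, the distribution $e_H$ is the Haar
measure of mass one on $H$.

Let $B(G)$ be the extended building. It contains $B(L)$, on which the real span
$a_L$ of the central cocharacters of $L$ acts by translations. A vector
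$\nu\in a_L$ \emph{defines} the parabolic subgroup whose roots are those
non-negative on $\nu$. Let $G_{x,s}$ and $G_{x,s+}$, for $s\ge0$, be the
Moy--Prasad subgroups. For a subgroup $H$ put $H_{x,s}=H\cap G_{x,s}$ and
$H_{x,s+}=H\cap G_{x,s+}$, and abbreviate $H_x=H_{x,0}$, $H_x^+=H_{x,0+}$. Thus
$G_x$ is the parahoric subgroup.

We use the following facts \cite{BT,MP1,MP2}, \cite[Ch.~13]{KP}. In them $S$ is a
maximal split torus whose apartment contains $x$, and $Z$ is its centraliser.
\begin{itemize}
\item[(F1)] The $G_{x,s}$, $s>0$, are open normal pro-$p$ subgroups of $G_x$ and
form a basis of neighbourhoods of $1$. The filtration is $G$-equivariant and
left continuous, its jumps are discrete, and $[G_x^+,G_{x,s}]\subset G_{x,s+}$.
\item[(F2)] $G_{x,s}$ is generated by a subgroup $Z_s$ of $Z$, independent of $x$
in the apartment, and by the affine root groups $U_\psi$ with $\psi(x)\ge s$. Let
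$P=LN$ and $Q=L'N'$ with $L,L'\supset Z$. Then $L_{x,s}$ is the filtration of
$L$, and depends only on $x+a_L$. We have $P_{x,s}=L_{x,s}N_{x,s}$ and
$N_{x,s}=(N\cap Q)_{x,s}(N\cap\ov N')_{x,s}$. For $s>0$ we have
$G_{x,s}=N_{x,s}L_{x,s}\ov N_{x,s}$. The factors may be taken in any order.
\item[(F3)] If $\nu\in a_L$ defines $P=LN$ and $y=x+\epsilon\nu$ with
$\epsilon>0$ small (depending on $s$), then
\[G_{y,s}=G_{x,s+}P_{x,s},\qquad G_{y,s+}=G_{x,s+}N_{x,s}.\]
Moreover $G_y$ is its own normaliser in $G_x$, and $G_x$ is the union of the sets
$P_xwG_y$ with $w\in G_x$ normalising $S$ (Bruhat decomposition).
\item[(F4)] If $x$ lies in an alcove, every parabolic subgroup is
$G_x^+$-conjugate to exactly one parabolic subgroup containing $Z$ (Iwasawa
decomposition).
\end{itemize}
The Moy--Prasad isomorphism with the Lie algebra is not used, so wild
ramification plays no role.

\section{Iwahori decompositions and types}\label{siwa}

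\para{Split representations}\label{split}
Let $P=LN$, and let $K=G_{y,s+}$ with $y\in B(L)$ and $s\ge0$. The groups
$G_{y,s}$ with $s>0$ are of this form. Representations of $K$ are smooth and
complex, and $e_\pi$ is the central idempotent of an irreducible one. In
\ref{split}--\ref{orbit} we write $e_N$ for $e_{N\cap K}$ and $\pi^N$ for
$e_N\pi$. An irreducible $\pi$ is \emph{$L$-split} if $\pi^N\ne0$ and
$\pi^{\ov N}\ne0$. Its \emph{$L$-component} is then the representation
$\pi_L=\pi^N$ of $L\cap K$.

\begin{prop}\label{iwa}
\begin{enumerate}
\item The map $\pi\mapsto\pi_L$ is a bijection from the $L$-split representations
to the irreducible representations of $L\cap K$. If $\pi$ is $L$-split and
$\sigma=\pi_L$, then $\pi^{\ov N}\simeq\sigma$ and
\[e_Ne_{\ov N}e_\sigma=e_Ne_{\ov N}e_\pi\ne0,\qquad
e_Ne_{\ov N}e_Ne_\pi=c\,e_Ne_\pi,\]
where $c$ is a power of $p$.
\item These notions depend only on $L$, not on $P$.
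\item Let $L'\subset L$ and $y\in B(L')$. Then $\pi$ is $L'$-split if and only if
$\pi$ is $L$-split and $\pi_L$ is $L'$-split. In that case
$\pi_{L'}=(\pi_L)_{L'}$.
\item Let $K'\subset K$ be a second group as in \ref{split}. If $\pi$ is
$L$-split and $\pi_L$ contains an irreducible representation $\sigma'$ of
$L\cap K'$, then $\pi$ contains the $L$-split representation of $K'$ with
component $\sigma'$.
\item If $n\in N$ normalises $K$, then $({}^n\pi)^N\simeq\pi^N$ as
representations of $L\cap K$, for every $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Dividing by a deep filtration subgroup, we may treat $K$ as a finite $p$-group.

i) By the Iwahori decomposition, $e_N\CC[K]e_{\ov N}$ is free over
$\CC[L\cap K]$ with basis $e_Ne_{\ov N}$. Hence there is an isomorphism of
$(L\cap K)$-bimodules
\[\bigoplus_\pi\Hom(\pi^{\ov N},\pi^N)\simeq\bigoplus_\sigma\End(\sigma).\]
The right side contains each $\sigma\otimes\sigma^*$ once, and nothing else. So
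for $L$-split $\pi$ the spaces $\pi^N$ and $\pi^{\ov N}$ are irreducible and
isomorphic, and each $\sigma$ arises from exactly one $\pi$. The generator
$e_Ne_{\ov N}$ is non-zero on each $L$-split $\pi$ and zero on the others, which
gives the first formula. Schur's lemma gives the second for some scalar $c$. The
coefficient of $1$ in the first formula is $\dim(\sigma)^2/|K|$ on the left and
$c\dim(\sigma)\dim(\pi)/|K|$ on the right. Thus $c=\dim\sigma/\dim\pi$.

ii) If $LN'$ is another parabolic subgroup, (F2) gives
$e_Ne_{\ov N}=e_Ne_{N'}e_{\ov N}$. So $\pi^{N'}$ contains a copy of $\pi_L$, and
the same holds for $\ov N'$.

iii) If $L'N'$ is parabolic in $L$, then
$e_{NN'}e_{\ov N\ov N'}=e_Ne_{\ov N}\,e_{N'}e_{\ov N'}$.

iv) The operator $e_Ne_{\ov N}e_{\sigma'}$ is non-zero on $\pi$, and it equals
$e_N(e_{N\cap K'}e_{\ov N\cap K'}e_{\sigma'})e_{\ov N}$. Apply i) to $K'$.

v) Conjugation by $n$ preserves $N\cap K$ and is trivial on
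$(P\cap K)/(N\cap K)$.
\end{proof}

By ii) and iii), an $L$-split representation has non-zero vectors fixed by
$N_Q\cap K$, for every parabolic subgroup $Q\supset L$.

\begin{lemma}\label{orbit}
Suppose that $K$ is a normal subgroup of $G_x^+$, where $x\in B(L)$, and let
$\pi$ be $L$-split. Every $G_x^+$-conjugate $\pi'$ of $\pi$ with $\pi'^N\ne0$ is
a $P_x^+$-conjugate of $\pi$. If $\rho$ is an irreducible representation of
$G_x^+$ containing $\pi$, the constituents of $\rho^N$ under $L\cap K$ are the
$L_x^+$-conjugates of $\pi_L$.
\end{lemma}

\begin{proof}
Write $\pi'={}^{q\bar n}\pi$ with $q\in P_x^+$ and $\bar n\in\ov N_x^+$. Then
${}^{\bar n}\pi$ has non-zero $N$-invariants, and by \ref{iwa}~v) it has the same
$\ov N$-invariants as $\pi$. So ${}^{\bar n}\pi\simeq\pi$ by \ref{iwa}~i). The
last assertion follows from Clifford's theorem and \ref{iwa}~v).
\end{proof}

\para{Types}\label{types}
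A \emph{type} of $G_{x,s+}$ is a $G_x^+$-conjugacy class $\theta$ of irreducible
representations of this group. It restricts to a single type of each smaller
group of the filtration. For a parabolic subgroup $Q$, we say that $\theta$ is
\emph{$Q$-degenerate} if some member has non-zero $(N_Q)_{x,s+}$-invariants. We
say that $\theta$ is \emph{cuspidal} if it is $Q$-degenerate for no $Q\ne G$.
The same words apply to types of Levi subgroups.

For $x\in B(L)$, call $\theta$ \emph{$L$-split} if it has an $L$-split member.
This holds if and only if $\theta$ is both $P$-degenerate and $\ov P$-degenerate.
Indeed, if $\pi$ has $N_{x,s+}$-invariants and ${}^{\bar nq}\pi$ has
$\ov N_{x,s+}$-invariants, with $\bar n\in\ov N_x^+$ and $q\in P_x^+$, then
${}^q\pi$ has both. By \ref{orbit}, the components of the $L$-split members form
a type $\theta_L$ of $L_{x,s+}$. The map $\theta\mapsto\theta_L$ is a bijection
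from $L$-split types to types of $L_{x,s+}$; we denote its inverse by
$\sigma\mapsto I_x(\sigma)$. From \ref{iwa}~v) and \ref{orbit} we get:
\begin{equation}\tag{$*$}
\text{if $n\in N_x$ and both $\theta$ and ${}^n\theta$ are $L$-split, then
${}^n\theta=\theta$.}
\end{equation}

\para{Coefficients}
Put $\Lambda=\ZZ[\frac1p,\mu_{p^\infty}]\subset\CC$. It is a free $\zp$-module.
The group algebra over $\Lambda$ of a finite $p$-group is a product of matrix
algebras over $\Lambda$, indexed by the irreducible complex representations. So a
smooth $\Lambda K$-module $Y$ is the direct sum of its isotypic parts
$Y_\pi=e_\pi Y$. If $Y_\pi\ne0$, we say that $Y$ \emph{contains} $\pi$; an
idempotent of $\Lambda K$ is then non-zero on $Y_\pi$ if and only if it is
non-zero on $\pi$. The constant $c$ of \ref{iwa} is a unit of $\Lambda$. For a
type $\theta$ we put $Y_\theta=\sum_{\pi\in\theta}Y_\pi$.

\begin{lemma}\label{up}
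Let $\theta$ be an $L'$-split type of $G_{x,s+}$, let $Q=LN$ with $L\supset L'$,
and put $K=G_{x,s+}N_{x,s}$. Let $Y$ be a smooth module, over $\Lambda$ or $\CC$,
for a group containing $G_x^+$ and $K$. If $e_{N_{x,s}}Y_\theta\ne0$, then $Y$
contains an $L'$-split representation $\pi$ of $K$ such that $\pi$ contains a
member of $\theta$ and $\pi_L\in\theta_L$.
\end{lemma}

\begin{proof}
By (F3), $K$ is a group as in \ref{split}. Choose $\tau\in\theta$ and an
irreducible $\pi$ of $K$ with $e_{N_{x,s}}e_\pi Y_\tau\ne0$. Then $\pi$ has
$N_{x,s}$-invariants and contains $\tau$, and $\tau$ has $N_{x,s+}$-invariants.
The group $Q_x^+$ normalises $K$ and $N_{x,s}$. By \ref{orbit} we may conjugate
$\tau$ and $\pi$ by one of its elements and assume that $\tau$ is $L'$-split.
Then $\pi$ has invariants under $\ov N\cap K=\ov N_{x,s+}$. So $\pi$ is
$L$-split, and $\pi_L=\tau_L$ because $L\cap K=L_{x,s+}$. Conclude by
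\ref{iwa}~iii).
\end{proof}

\section{Good types}\label{sgood}

\para{Definition and main statements}\label{good}
A type $\theta$ of $G_{x,s+}$ is \emph{good} if it is given with Levi subgroups
$L_t$, for $t>s$, such that
\begin{itemize}
\item $x\in B(L_t)$, and $L_t\subset L_{t'}$ whenever $t\ge t'$;
\item the restriction of $\theta$ to $G_{x,t}$ is $L_t$-split, with cuspidal
$L_t$-component.
\end{itemize}
The largest of the $L_t$ is the \emph{support} of $\theta$. For example, the
trivial type is good, with all $L_t$ equal to a minimal Levi subgroup.

Let $L$ contain all the $L_t$. By \ref{iwa}~iii) and iv), an $L$-split type is
good for the family $(L_t)$ if and only if its $L$-component is. In particular,
if $\sigma$ is a good type of $L_{x,s+}$, then \emph{$I_y(\sigma)$ is good, with
the same support, for every $y\in x+a_L$.}

\begin{prop}\label{conj}
Let $\theta$ be a good type of $G_{x,s+}$ with support $L$, and let $P=LN$. If
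$\theta$ is $Q$-degenerate, there is $h\in N_xG_x^+$ such that
${}^h\theta=\theta$ and ${}^hQ\supset L$.
\end{prop}

\begin{theo}\label{exist}
Let $E$ be a non-zero smooth $\Lambda G$-module. There are a parabolic subgroup
$LN$, a point $x\in B(L)$, a good type $\sigma$ of $L_x^+$ and a non-zero
$\xi\in E$ such that:
\begin{enumerate}
\item $\xi$ is fixed by $N_x$ and lies in $E_{I_x(\sigma)}$;
\item $e_{N'_x}\xi=0$ for every proper parabolic subgroup $L'N'$ of $L$;
\item every affine root vanishing at $x$ is constant on $x+a_L$.
\end{enumerate}
\end{theo}

\para{Proof of \ref{conj}}
We use induction along the filtration, starting from its deep end. If $\theta$ is
trivial, then $L$ is minimal, $N_xG_x^+$ is the pro-$p$ radical of an Iwahori
subgroup by (F3), and (F4) gives the result.

Now regard $\theta$ as a type of $G_{x,t}$ with $t>0$, and assume the result for
its restriction $\theta'$ to $G_{x,t+}$. Let $L'\subset L$ be the support of
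$\theta'$, and choose a parabolic subgroup $L'N'\subset P$. Since $\theta'$ is
$Q$-degenerate, there is $h\in N'_xG_x^+\subset P_xG_x^+$ such that
${}^h\theta'=\theta'$ and $Q_0={}^hQ$ contains $L'$. Write $Q_0=L_0N_0$ with
$L_0\supset L'$.

\emph{First step: $Q_0$ contains $L$.} Let $\rho$ be an irreducible
representation of $G_x^+$ containing ${}^h\theta$. It has
$(N_0)_{x,t}$-invariants, and $\rho=\rho_{\theta'}$. By \ref{up}, it contains an
$L'$-split representation $\pi$ of
\[K=G_{x,t+}(N_0)_{x,t}.\]
This group is normal in $G_x^+$, because $G_{x,t}/G_{x,t+}$ is central in
$G_x^+/G_{x,t+}$. The component $\pi_L$ is $L'$-split, so it has invariants under
$K\cap N_0\cap L=(N_0\cap L)_{x,t}$.

On the other hand, write $h\in G_x^+\,l\,N_x$ with $l\in L_x$. By
\ref{iwa}~v) and \ref{orbit}, the space $\rho^{N_{x,t}}$ is non-zero and its
constituents under $L_{x,t}$ belong to the cuspidal type ${}^l\theta_L$. This
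space is stable under $L_x^+$ and lies in $\rho^{N\cap K}$. By \ref{orbit},
applied now to $K$, it contains $\pi_L$. So it has
$(N_0\cap L)_{x,t}$-invariants. Since $N_0\cap L$ is the unipotent radical of the
parabolic subgroup $Q_0\cap L$ of $L$, cuspidality forces $Q_0\supset L$.

\emph{Second step: correcting $h$.} We have $h^{-1}\in G_x^+N_xL_x$ and
$N_x=(N\cap\ov N_0)_x(N\cap Q_0)_x$. Hence $Q={}^{gn}Q_0$ with $g\in G_x^+$ and
$n\in(N\cap\ov N_0)_x$, and ${}^{n^{-1}}\theta$ is $Q_0$-degenerate. As
$L\subset L_0$, the type $\theta$ is $L_0$-split. It is therefore
$\ov Q_0$-degenerate, and so is ${}^{n^{-1}}\theta$, since $n\in\ov N_0$. Thus
${}^{n^{-1}}\theta$ is $L_0$-split, and it equals $\theta$ by $(*)$. The element
$(gn)^{-1}$ has the required properties. \qed

\begin{lemma}\label{descent}
Suppose that a smooth $\Lambda G$-module $E$ contains a good type $\theta$ of
$G_{x,s+}$ with support $L'$. Then there are a parabolic subgroup $Q=LN$ with
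$L\supset L'$ and a non-zero $\xi\in E$ with the following properties, where
$y=x+\epsilon\nu$ is attached to $Q$ as in {\rm(F3)}.
\begin{enumerate}
\item $\xi$ is fixed by $N_{x,s}$ and lies in $E_{I_y(\theta_L)}$.
\item $e_{N'_{x,s}}\xi=0$ for the unipotent radical $N'$ of every proper
parabolic subgroup of $L$.
\end{enumerate}
If $s>0$, then $E$ contains a good type of $G_{y,s'+}$ with support $L$, for some
$s'$ with $0\le s'<s$.
\end{lemma}

\begin{proof}
Choose $Q$ minimal among the parabolic subgroups, $G$ included, such that
$e_{(N_Q)_{x,s}}E_\theta\ne0$. Then $\theta$ is $Q$-degenerate. By \ref{conj}, we
may conjugate $Q$ by an element of $G_x$ which preserves $E_\theta$, and assume
that $Q=LN$ with $L\supset L'$. Lemma \ref{up} gives a representation $\pi$ of
$N_{x,s}G_{x,s+}=G_{y,s+}$ which belongs to $I_y(\theta_L)$. Any non-zero
$\xi\in e_{N_{x,s}}E_\pi$ satisfies i). As $E_\pi$ is generated under $N_{x,s}$
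by $E_\pi\cap E_\theta$, we have $\xi\in e_{N_{x,s}}E_\theta$. Now $N'N$ is the
unipotent radical of a parabolic subgroup strictly contained in $Q$, so
minimality gives ii).

Let $s>0$, and choose an irreducible representation $\tau$ of $L_{x,s}$ with
$e_\tau\xi\ne0$. Let $\sigma$ be its type. Condition ii) holds for all
$L_x$-translates of $\xi$, so $\sigma$ is cuspidal. By i), the restriction of
$\sigma$ to $L_{x,s+}$ is $\theta_L$. Hence $\sigma$ is good, with support $L$.
The vector $e_\tau\xi$ still satisfies i), so \ref{iwa}~i) for $G_{y,s+}$ gives
\[e_{\ov N_{x,s+}}e_{N_{x,s}}e_\tau\xi\ne0.\]
Since $G_{y,s}=\ov N_{x,s+}L_{x,s}N_{x,s}$, the same statement for $G_{y,s}$
shows that $E$ contains the good type $I_y(\sigma)$ of $G_{y,s}$. Finally,
$G_{y,s}=G_{y,s'+}$ for $s'$ slightly less than $s$.
\end{proof}

\para{Proof of \ref{exist}}
The module $E$ contains the trivial type of a deep enough group. Among all good
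types contained in $E$, choose one, at a point $x_0$, whose support $L'$ has
maximal dimension. Consider all good types $\theta$ contained in $E$, of groups
$G_{x,s+}$ with $x\in x_0+a_{L'}$, whose support is $L'$. Let $s_0$ be the
infimum of the corresponding $s$.

This infimum is attained. Take a sequence $(x_n,s_n,\theta_n)$ with $s_n\to s_0$.
The centre of $L'$ acts cocompactly on $x_0+a_{L'}$, so after conjugating we may
assume that $x_n$ tends to a point $x$. By (F2), for large $n$ we have
\[G_{x,s_0+}\subset G_{x_n,s_n+}\qquad\text{and}\qquad
L'_{x,s_0+}=L'_{x_n,s_n+}.\]
By \ref{iwa}~iv), $E$ then contains the type $\theta=I_x((\theta_n)_{L'})$ of
$G_{x,s_0+}$, which is good with support $L'$.

Apply \ref{descent} to $\theta$. If $s_0>0$, we obtain a good type with support
$L\supset L'$, at a point of $x+a_L$ and with $s'<s_0$. The choice of $L'$ forces
$L=L'$, and this contradicts the definition of $s_0$. So $s_0=0$, and
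\ref{descent} gives the theorem at the point $y$, with $\sigma=\theta_L$. \qed

\section{Wall crossing and the parabolic functors}\label{spar}

\begin{prop}\label{wall}
Let $Q=LN$, and let $y\in B(L)$ be such that the gradients of the affine roots
vanishing at $y$ have proportional restrictions to $a_L$. Let $\xi$ be an element
of a module over the algebra of compactly supported $\Lambda$-valued
distributions on $G$. Assume that $\xi$ is fixed by $\ov N_y$, that
$e_\sigma\xi=\xi$ for a good type $\sigma$ of $L_y^+$, and that $e_{N'_y}\xi=0$
for the unipotent radical $N'$ of every proper parabolic subgroup of $L$. Then
\[e_{N_y}\xi=0\quad\Longrightarrow\quad e_{N_y^+}\xi=0.\]
\end{prop}

\begin{proof}
Move $y$ slightly, in a direction of $a_L$ defining $\ov Q$, to a point $z$. Then
\[G_z=N_y^+L_y\ov N_y=G_z^+L_y,\qquad G_z^+=N_y^+L_y^+\ov N_y.\]
Put $v=e_{N_y^+}\xi=e_{N_y^+}e_{\ov N_y}e_\sigma\xi$, and let $Y$ be the
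$\Lambda G_z$-module generated by $v$. By \ref{iwa}~i), $Y$ is smooth and
$v\in Y_\theta$, where $\theta=I_z(\sigma)$ is a good type of $G_z^+$. Thus $Y$
is the sum of the $L_y$-translates of $Y_\theta$. Since $\xi$ is fixed by
$\ov N_y$, the space $e_{N_y^+}Y$ is spanned by the $L_y$-translates of $v$. So it
has no non-zero $N'_y$-invariants, for any $N'$ as in the statement.

Fix a maximal split torus $S$ of $L$ whose apartment contains $y$, and let $Z$ be
its centraliser.

\emph{First step: if $Q_1\supset Z$ is a parabolic subgroup and $Y$ has non-zero
$(N_{Q_1})_z$-invariants, then $Q_1\supset L$.} Some $L_y$-conjugate $Q_2$ of
$Q_1$ satisfies $e_{(N_{Q_2})_z}Y_\theta\ne0$. By \ref{conj}, after a further
conjugation under $G_z$, we may assume that $Q_2$ also contains the support $L'$
of $\theta$. By \ref{up}, $Y$ contains an $L'$-split representation of
$G_z^+(N_{Q_2})_z$. This representation has invariants under
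$N_y^+(N_{Q_2}\cap L)_y$, because $N(N_{Q_2}\cap L)$ is the unipotent radical of
a parabolic subgroup containing $L'$. Hence $Q_2\supset L$. Since $G_z=G_z^+L_y$,
the groups $Q_1$ and $Q_2$ are conjugate under $G_z^+$. Both contain $Z$, so they
are equal by (F4).

\emph{Second step.} Suppose that $e_{N_y}\xi=0$. Then $\sum_uuv=0$, where $u$
runs over $N_y/N_y^+$, and therefore
\[\sum_{u\in N_y/N_y^+}e_{N_y^+}e_{\ov N_y}\,u\,v=0.\]
By \ref{iwa}~i), the term $u=1$ is $cv$, with $c$ a power of $p$. It remains to
show that the other terms vanish.

If $u\notin N_y^+$, then $u\notin G_z$. So $u\in\ov Q_ywb$, where $b\in G_z$ and
$w\in G_y\smallsetminus G_z$ normalises $S$. Put $Q_1=w^{-1}\ov Qw$,
$N_1=w^{-1}\ov Nw$ and $\ov N_1=w^{-1}Nw$. Up to an element of $L_yw$ on the
left, our term is
\[e_{(\ov N_1)_y^+}\,e_{(N_1)_y}\,bv.\]
By the first step it is zero unless $Q_1\supset L$. Assume this, so that $Q_1$
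has Levi factor $L$.

By the hypothesis on $y$, the parabolic subgroups with Levi factor $L$ give at
most two subgroups of $G_y/G_y^+$. They are the images of $Q_y$ and $\ov Q_y$,
according to the sign of one linear form on a defining vector. As $w$ does not
normalise $G_z$, the group $Q_1$ gives the same subgroup as $Q$. Therefore
\[(N_1)_y\subset N_yG_y^+\qquad\text{and}\qquad(N\cap\ov N_1)_y\subset G_y^+.\]
The second inclusion and $N_y=(N\cap\ov N_1)_y(N\cap N_1)_y$ allow us to rewrite
the term as
\[e_{(\ov N_1)_y^+}\,e_{N_y}\,\mu\,\xi,\qquad\mu=e_{(N_1)_y}\,b\,e_{N_y^+}.\]
By the first inclusion, $\mu$ is supported on $N_yG_z=N_yL_y\ov N_y$. So
$e_{N_y}\mu\xi$ is a combination of $L_y$-translates of $e_{N_y}\xi$, which is
zero.
\end{proof}

The next statement is Jacquet's lemma without any admissibility hypothesis.

\begin{theo}\label{jacquet}
Let $P=MU$, let $U_1$ be a compact open subgroup of $U$, and let
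$V\in\Mod_R(G)$. Then $V^{U_1}\to V_{\ov U}$ is surjective.
\end{theo}

\begin{proof}
Replacing $V$ by $V\otimes_{\zp}\Lambda$, we may assume that $R=\Lambda$.
Compactly supported distributions act on $V^*=\Hom_\ZZ(V,\mathbb Q/\ZZ)$. Let $E$
be the set of $\xi\in V^*$ that are fixed by $\ov U$ and by an open subgroup of
$M$, and killed by $e_{U'}$ for some compact open $U'\subset U$. It is a smooth
$\Lambda M$-module. The cokernel of our map is a smooth module for an open
pro-$p$ subgroup of $M$, and its smooth characters lie in $E$. So it suffices to
show that $E=0$.

Suppose not. Apply \ref{exist} to the group $M$, and denote the resulting data by
$L\ov N^M$, $x$, $\sigma$ and $\xi$. Put $N=N^MU$, and choose $\lambda\in a_M$
defining $P$. The affine roots of $G$ which are not constant on $x+a_L$ cut out a
locally finite family of hyperplanes in this space. By \ref{exist}~iii), those
coming from $M$ avoid $x$, and we may move $x$ slightly in $x+a_L$ without
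changing anything. For generic $x$, each point $y=x+t\lambda$ lies on at most one
hyperplane. Then $\xi$ satisfies the hypotheses of \ref{wall} at each such $y$.

We have $N_y=N^M_xU_y$ and $N_y^+=N_x^MU_y^+$. The operators $e_{U_y}$ and
$e_{U_y^+}$ commute with $M_x$. By \ref{iwa}~i), the operator $e_{N^M_x}$ is
injective on the $\ov N^M_x$-invariant vectors of type $I_x(\sigma)$ for $M_x^+$.
So \ref{wall} says that
\[e_{U_y}\xi=0\quad\Longrightarrow\quad e_{U_y^+}\xi=0.\]
As $t$ goes from $-\infty$ to $+\infty$, the groups $U_y$ increase from $\{1\}$
to $U$. Hence $e_{U_y}\xi$ is non-zero for $t\ll0$ and zero for $t\gg0$. By (F3),
there is a least $t$ for which it is zero, and for this $t$ we have
$e_{U_y^+}\xi\ne0$. This is a contradiction.
\end{proof}

Now let $x\in B(M)$ and $K=G_{x,r+}=K_+K_0K_-$, where the factors are the
intersections with $U$, $M$ and $\ov U$. Let $z$ be a central element of $M$
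which strictly contracts $U$, and put $T=e_Kze_K$.

\begin{coro}\label{stab}
For all large $n$ and all $V\in\Mod_R(G)$, we have
$V^K=\ker T^n\oplus T^nV^K$, the operator $T$ is bijective on $T^nV^K$, and the
projection $j:V\to V_U$ induces an isomorphism $T^nV^K\simeq(V_U)^{K_0}$.
\end{coro}

\begin{proof}
For $v\in V^K$ we have $T^mv=e_{K_+}z^mv=z^me_{z^{-m}K_+z^m}v$. So $jT=zj$ on
$V^K$, and the kernel of $j$ on $V^K$ is $\bigcup_m\ker T^m$. For $v\in V^{K_-}$
we have $j(e_Kv)=e_{K_0}j(v)$. By \ref{jacquet} for $\ov P$, the map
$j:V^K\to(V_U)^{K_0}$ is therefore surjective.

Take $V=C_c(G/K,\zp)$, so that $V^K=\HH_{\zp}(G,K)$. There is $h\in V^K$ with
$j(Th)=j(e_K)$, whence $T^n=T^{n+1}h$ for large $n$. Apply this to
$(\ov P,z^{-1})$ and use the anti-involution $g\mapsto g^{-1}$: we get
$T^n=h'T^{n+1}$ for some $h'$ and large $n$. Thus, on any $V^K$, the operators
$T^n$ and $T^{n+1}$ have the same image and the same kernel. The assertions
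follow.
\end{proof}

\para{Proof of Theorem \ref{thadj}}
This is Bernstein's formal argument \cite{Ber}. Put
\[\hat V=\Hom_G(C_c^\infty(G),V)=\varprojlim_{K'}V^{K'},\]
where $K'$ runs over the open pro-$p$ subgroups and the transition maps are the
$e_{K'}$. Integration along $\ov P$ identifies $i_{\ov P}E$ with the
$\ov P$-coinvariants of $C_c^\infty(G)\otimes\delta_PE$. Hence
\[\Hom_G(i_{\ov P}E,V)=\Hom_M(\delta_PE,\hat V^{\ov U}).\]
If $\xi\in\hat V^{\ov U}$ is smooth under $M$ and $U'\subset U$ is compact open,
then $e_{U'}\xi$ lies in $V$, and $j(e_{U'}\xi)$ does not depend on $U'$. This
defines a natural $M$-map from the smooth part of $\hat V^{\ov U}$ to $V_U$. We
check that it is bijective on $K_0$-invariants, for every $r$.

To $\xi\in\hat V^{\ov UK_0}$ attach the vectors $v_m=e_{K_+}z^{-m}\xi\in V^K$,
$m\ge0$. They satisfy $Tv_{m+1}=v_m$. Conversely, such a sequence comes from
exactly one $\xi$, given by $e_{K'}\xi=e_{K'}z^mv_m$ for large $m$. By
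\ref{stab}, the map $(v_m)\mapsto j(v_0)$ is a bijection from these sequences to
$(V_U)^{K_0}$. \qed

\section{Noetherianity}\label{snoeth}

\para{Some elements of the complex centre}\label{centre}
We use two classical results on complex representations.
\begin{itemize}
\item The centre of $\Mod_\CC(G)$ is the ring of regular functions on the variety
of conjugacy classes of cuspidal pairs $(M,\sigma)$. A function acts on an
irreducible representation by its value at the cuspidal support \cite{BD}.
\item The endomorphism which such a function induces on a normalised Jacquet
module along $LN$ is the action of its pull-back to the variety of $L$
\cite[2.4]{BDK}.
\end{itemize}

Put $\oo=\ZZ[\frac1p,\sqrt p]$, so that Jacquet functors can be normalised over
$\oo$. Fix a uniformiser $\varpi$ and a maximal split torus $S$, with centraliser
$Z$, Weyl group $W$ and cocharacter lattice $X$. The algebra $\cA=\oo[X]^W$ is
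finitely generated, and $\oo[X]$ is finite over it. Let $k$ be a multiple of
$|W|$. For a Levi subgroup $M\supset Z$ and $\lambda\in X$, the element
\[z_M(\lambda)=\Big(\frac k{|W_M|}\sum_{w\in W_M}w\lambda\Big)(\varpi)\]
is central in $M$. Extend $z_M$ linearly to $\oo[X]$. For $f\in\cA$, evaluating
the central character of $\sigma$ at $z_M(f)$ gives a regular function of the
class of $(M,\sigma)$. Let $c_{k,f}$ be the corresponding element of the centre.

The map $f\mapsto c_{k,f}$ is a ring homomorphism. We have
$c_{km,f}=c_{k,\psi^mf}$, where $\psi^m$ is induced by $\lambda\mapsto m\lambda$.
On a normalised Jacquet module along $LN$, with $L\supset Z$, the element
$c_{k,f}$ acts as the element attached to $(k,f)$ for the group $L$.

Fix a special point $x_0$ of the apartment of $S$, with stabiliser $G_0$. Put
$K=G_{x_0,r+}$, a normal subgroup of $G_0$, and $\HH=\HH_\oo(G,K)$. We regard the
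elements of $\HH$ as functions, giving $K$ volume $1$.

\begin{prop}\label{finite}
For all sufficiently divisible $k$:
\begin{enumerate}
\item $c_{k,f}e_K\in\HH$ for every $f\in\cA$;
\item this action makes $\HH$ a finitely generated $\cA$-module.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the semisimple $F$-rank. Fix a minimal parabolic subgroup
containing $Z$, and let $P=LN$ run over the standard maximal proper parabolic
subgroups. Choose $k$ such that the proposition holds for all the pairs
$(L,K\cap L)$ and all multiples of $k$. Write $c_f=c_{k,f}e_K$. For each $P$,
choose $z_P$ and $T_P=e_Kz_Pe_K$ as in \ref{stab}, and take $n$ large enough for
all of them. Let $I\subset\HH$ be the two-sided ideal generated by the $T_P^n$.

\emph{First step: distant double cosets lie in $I$.} The Cartan decomposition
reads $G=G_0Z^+G_0$, where $Z^+$ is the monoid of contracting elements of $Z$.
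The map $z\mapsto e_Kze_K$ is multiplicative on $Z^+$. Outside a set which is
compact modulo the centre, every element of $Z^+$ lies in some $Z^+z_P^n$. So
there is a set $\Omega\subset G$, compact modulo the centre and stable under
inversion, $G_0\times G_0$ and the centre, such that
\begin{equation}\tag{$**$}
e_Kge_K\in\bigcup_P\HH\,T_P^n\,G_0\subset I\qquad\text{for all }g\notin\Omega.
\end{equation}

\emph{Second step: $c_fI\subset I$.} Let $V=C_c(G/K,\oo)$, so that $V^K=\HH$. By
\ref{stab} we have $T_P^n\HH\simeq(V_N)^{K\cap L}$, compatibly with extension of
scalars to $\CC$. As $G=PG_0$, the normalised module $V_N$ is a finite direct sum
of copies of $C_c(L/K\cap L,\oo)$. By induction, $T_P^n\HH$ is therefore stable
under the $c_f$, and finite over $\cA$; here we use that $\oo[X]^{W_L}$ is finite
over $\cA$. Since $c_f$ is central, $c_fI\subset I$. Evaluating
$c_f\,e_Kg^{-1}e_K$ at $1$ and using $(**)$, we deduce that
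\[c_f(g)\in\oo\qquad\text{for all }g\notin\Omega.\]

\emph{Third step: a common denominator.} Let $\varepsilon\in\HH\otimes\CC$ be the
central idempotent of the cuspidal components. It kills $I$, by \ref{stab}. An
irreducible representation with non-zero $K$-invariants killed by $I$ has a
coefficient supported in $\Omega$, by $(**)$, and so is cuspidal. Hence
$I\otimes\CC=(1-\varepsilon)(\HH\otimes\CC)$. The unit of this ring is the unique
solution of a linear system defined over $\oo$. So $d(1-\varepsilon)\in I$ for
some integer $d\ge1$.

Let $X'$ be the kernel of $\sum_{w\in W}w$ on $X$. Put $B=\oo[X']$ and
$\cA'=B^W$, and let $\mm\subset\cA'$ be the augmentation ideal. For
$\lambda\in X'$ we have $z_G(\lambda)=1$. So if $f\in\mm$, then
$\varepsilon c_f=0$, and
\[d\,c_f=c_f\cdot d(1-\varepsilon)\in I.\]
Moreover, for $\lambda\in X'$ all the $z_M(\lambda)$ lie in the common kernel
$G^1$ of the unramified characters of $G$. Thus $c_f$ is invariant under
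unramified twists, that is, supported in $G^1$.

\emph{Fourth step: proof of i).} Let $f\in\mm$. The part of $c_f$ outside
$\Omega$ is integral, so it lies in $I$. The rest has values in $d^{-1}\oo$ and
is supported in the compact set $\Omega\cap G^1$. So the image of $\mm$ in
$(\HH\otimes\CC)/I$ is a finitely generated $\oo$-module killed by $d$, hence
finite. Therefore
\[\mathfrak a=\{f\in\mm:\ c_f\in I\}\]
has finite index in $\mm$, and it is an ideal of $\cA'$ by the second step. The
annihilator $\mathfrak b$ of $\mm/\mathfrak a$ has finite index in $\cA'$.

The Artin--Rees lemma for the finite $\cA'$-modules $\mm\subset B$ gives an
integer $e$ with $\mm\cap\mathfrak b^eB\subset\mathfrak b\mm\subset\mathfrak a$.
The ring $B/\mathfrak b^eB$ is finite, so the image of $X'$ in its unit group has
finite exponent $m$. Then
$\psi^m(\mm)\subset\mm\cap\mathfrak b^eB\subset\mathfrak a$. Thus
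$c_{km,f}e_K\in\HH$ for all $f\in\cA'=\oo\oplus\mm$.

The same holds for $f\in\oo[X^W]$, since $\lambda\in X^W$ acts as the central
element $(km\lambda)(\varpi)$. Finally $|W|X\subset X^W\oplus X'$, so
$\psi^{|W|}(\cA)\subset\oo[X^W]\,\cA'$. Hence i) holds for every multiple of
$km|W|$.

\emph{Fifth step: proof of ii).} Replace $k$ by such a multiple, and consider the
$\cA$-linear map
\[\HH\longrightarrow\bigoplus_P\bigoplus_{g\in G_0/K}T_P^n\HH,\qquad
a\longmapsto(T_P^n\,g\,a).\]
Its target is finite over $\cA$ by the second step. By $(**)$, an element of its
kernel is killed by $e_Kge_K$ for all $g\notin\Omega$, so it is supported in
$\Omega$. The functions supported in $\Omega$ form a finite module over
$\oo[X^W]$, which acts through a cocompact subgroup of the centre of $G$. As
$\cA$ is noetherian, ii) follows.
\end{proof}

\para{Proof of Theorem \ref{thnoeth}}
Let $R$ be noetherian. By \ref{finite}, the algebra
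$\HH_R(G,K)\otimes_{\zp}\oo$ is finite over the image of
$\cA\otimes_{\zp}R$, a noetherian central subalgebra. Since $\oo$ is free of rank
two over $\zp$, the algebra $\HH_R(G,K)$ is noetherian and finite over its
centre. Any open pro-$p$ subgroup $H$ contains such a $K$, and both properties
pass to $\HH_R(G,H)=e_H\HH_R(G,K)e_H$.

Now let $V$ be finitely generated and let $V'\subset V$. By \ref{level} below, we
can choose $K$ so that $V$ and $V'$ are both generated by their $K$-invariants.
Then $V^K$ is a finitely generated $\HH_R(G,K)$-module. So is its submodule
$V'^K$, and therefore $V'$ is finitely generated. \qed

\para{Remark}
The classical groups of \cite{Dat} include the full orthogonal groups, which are
disconnected. They are covered as well. Indeed \ref{jacquet} and \ref{stab}
involve only the identity component, and the deduction of second adjointness is
unchanged. A finitely generated module remains so on restriction to a subgroup of
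finite index, so the category is noetherian. Then so are the Hecke algebras,
since a left ideal of $\HH_R(G,H)$ is the space of $H$-invariants of the subobject
of $C_c(G/H,R)$ which it generates.

\appendix
\section{The level of subobjects}

The following statement belongs to the theory of depth of Moy and Prasad
\cite{MP2}; see \cite[II.5]{Vig} and the appendix of \cite{Dat} for general
coefficients. Good types give a short proof of it.

\begin{lemma}\label{level}
Let $V\in\Mod_R(G)$ be generated by its $G_{x_0,r+}$-invariants. There is
$r'\ge r$ such that every subobject of $V$ is generated by its
$G_{x_0,r'+}$-invariants.
\end{lemma}

\begin{proof}
As in \ref{jacquet}, we may assume that $R=\Lambda$. Since $G$ acts cocompactly
on $B(G)$, there is $r'$ such that every $G_{x,r+}$ contains a conjugate of
$G_{x_0,r'+}$. Taking invariants under a pro-$p$ group is exact. So it suffices
to show that every non-zero subquotient $E$ of $V$ has non-zero
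$G_{x,r+}$-invariants for some $x$.

By \ref{exist}, $E$ contains a good type $\theta$ of some $G_x^+$. Suppose that
$\theta$ is non-trivial on $G_{x,r+}$, and let $t>r$ be the largest number such
that it is non-trivial on $G_{x,t}$. By (F1), its restriction to $G_{x,t}$ is a
single character $\chi\ne1$. This is a good type; let $L$ be its support.

As $V$ contains $\chi$, we have $e_\chi e_{G_{y,r+}}\ne0$ for some $y\in Gx_0$.
So $\chi$ is trivial on $G_{x,t}\cap G_{y,r+}$. Take an apartment containing $x$
and $y$, and let $Q$ be the parabolic subgroup defined by $y-x$. By (F2) this
intersection contains $Q_{x,t}$. By \ref{conj}, we may conjugate $Q$ by an
element of $G_x$ fixing $\chi$ so that $Q\supset L$. Then $\chi$ is trivial on
$L_{x,t}$. Being $L$-split, it is trivial on $G_{x,t}$, a contradiction.
\end{proof}

\end{document}
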